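# A uniform local–global principle for algebras with involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local–global principle of Lewis–Unger and Becher–Unger says that an algebra with involution Ψ has zero signature if and only if some multiple of Ψ is hyperbolic. We show that the multiple can be chosen independently of Ψ. If the base field has Pythagoras number at most $2^k$, then $2^{k+2}$ copies suffice. This is optimal for $k=0$ and within a factor 2 of optimal for every $k$. In particular, it settles the question of Becher and Unger on pythagorean fields. The method also gives $p(K(X))\le 4p(K)$ for the Pythagoras number of any real field $K$. Finally, over arbitrary fields, we reduce the exponent in the Becher–Unger bound relating nilpotence and torsion from about $2n$ to about $\frac12(\log_2 n)^2$.

## 1. Introduction

Fields have characteristic different from 2. The *Pythagoras number* $p(K)$ is the least $p$ such that every sum of squares in $K$ is a sum of $p$ squares. The *level* $s(L)$ of a nonreal field $L$ is the least number of squares with sum $-1$.

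We use "$K$-algebra with involution" in the sense of [BU]. For any ring with involution $\Psi=(A,\sigma)$, we write $r\times\Psi$ for $M_r(A)$ with the involution $(a_{ij})^*=(\sigma(a_{ji}))$. We call Ψ *hyperbolic* if $A$ contains an idempotent $e$ with $\sigma(e)=1-e$.

### Previous results

Lewis and Unger [LU] proved the following theorem. It is reproved as the main theorem of Becher and Unger [BU, Theorem 6.5].

> A $K$-algebra with involution Ψ satisfies $\operatorname{sign}\Psi=0$ if and only if $2^m\times\Psi$ is hyperbolic for some $m$.

The principle was extended to preorderings in [BU], and to Azumaya algebras over semilocal rings by Astier and Unger [AU]. These statements do not bound $m$.

For quadratic forms over a real field, $2^m\ge p(K)$ suffices, by Pfister's work [Lam, Ch. XI]. For general algebras with involution I know of no earlier bound in terms of $p(K)$ alone, even for $p(K)=1$. Becher and Unger ask whether $2\times\Psi$ must be hyperbolic when $K$ is pythagorean and $\operatorname{sign}\Psi=0$ [BU, Question 7.5].

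The analogous problem for field extensions is classical. Pfister proved that $p(L)\le [L:K]\,p(K)$ for finite extensions of a real field $K$ [Pf, Ch. 7]. The growth of the Pythagoras number from $K$ to $K(X)$ is described as an open problem in [BZ, §1].

Under a stronger hypothesis on Ψ, the exponent $m$ can be bounded in terms of the degree. Put $n=\deg\Psi$, or $n=\frac12\deg\Psi$ if Ψ is symplectic. If $\Psi^{\otimes2}$ is split and hyperbolic, then $2^{\Delta(n)}\times\Psi$ is hyperbolic [BU, Theorem 7.1]. Here $\Delta(n)=2n-1-d(n)-d(n-1)$, and $d$ is the binary digit sum.

### New results

**Theorem A.** *Suppose $p=p(K)<\infty$. Let $m$ be an integer with $2^m\ge 3p+2$, or let $m=2$ if $p=1$. Then $2^m$ annihilates the torsion subgroup of the hermitian Witt group $W(A,\sigma)$, for every finite-dimensional semisimple $K$-algebra $A$ with $K$-linear involution σ.*

*In particular, if $p(K)\le 2^k$, then every $K$-algebra with involution Ψ satisfies*
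$$\operatorname{sign}\Psi=0\iff 2^{k+2}\times\Psi\text{ is hyperbolic}.$$

**Theorem B.** *Let $K$ be real with $p(K)<2^n$. Then $s(L)\le 2^n$ for every finite nonreal extension $L/K$. Consequently $p(K(X))\le 2^{n+1}$. Taking $n$ minimal gives $s(L)\le 2p(K)$ and $p(K(X))\le4p(K)$.*

**Theorem C.** *For every $n\ge1$ there is a real field $K$ with $p(K)<2^n$ that has*

1. *a biquadratic extension of level $2^n$, and*
2. *an algebra with orthogonal involution Ψ of degree 4 such that $\operatorname{sign}\Psi=0$ and $2^n\times\Psi$ is not hyperbolic.*

Thus the question of Becher and Unger has a negative answer, and the optimal multiple over pythagorean fields is exactly 4. The level bound in Theorem B is optimal for every $n$. For $k\ge1$, the best uniform multiple over fields with $p(K)\le2^k$ is $2^{k+1}$ or $2^{k+2}$. I do not determine which.

The last theorem needs no hypothesis on $p(K)$ and no splitting hypothesis.

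**Theorem D.** *Let Ψ be a $K$-algebra with involution. Put $n=\deg\Psi$, or $n=\frac12\deg\Psi$ if Ψ is symplectic, and let $\ell=\lfloor\log_2n\rfloor$. Suppose $\Psi^{\otimes r}$ is hyperbolic for some $r\ge2$. Then $2^m\times\Psi$ is hyperbolic, where*
$$m=1+\binom{\ell}{2}\quad\text{if }r=2,\qquad m=(r-1)\Bigl(1+\binom{\ell+1}{2}\Bigr)\quad\text{in general}.$$

For $r=2$ and $n=4,8,1024$, this gives $m=2,4,46$, whereas $\Delta(n)=4,11,2036$. No general bound can be smaller than $(r-1)\ell$. To see this, take the form $2^\ell\times\langle1\rangle$ over a field of level $2^{r\ell-1}$.

### Method

The space $M$ of real places of $K$ has covering dimension at most $p(K)$ (§3). A weakly hyperbolic algebra with involution gives a continuous family of real algebras over $M$, in each of which $\sigma(x)x=-1$ is solvable (§4). Scharlau's norm principle turns approximate solutions into exact similarity factors (§5). The dimension bound limits how many of these factors must be combined (§6).

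## 2. Similarity factors

Let $A$ be a finite-dimensional semisimple $K$-algebra with $K$-linear involution σ. We use the standard theory of hermitian forms [Sch, Ch. 7]. The group $W(A,\sigma)$ is a $W(K)$-module. Witt equivalent forms on isomorphic modules are isometric. A form $h$ satisfies $rh=0$ in $W(A,\sigma)$ if and only if $r\times\operatorname{Ad}(h)$ is hyperbolic, where $\operatorname{Ad}(h)$ is the adjoint algebra with involution.

For $g\in W(A,\sigma)$ put
$$G(g)=\{c\in K^\times:\langle c\rangle g=g\}.$$
This is a group containing $K^{\times2}$, and $G(g)\subseteq G(2g)$. The first lemma is Pfister's doubling argument.

**Lemma 2.1.** *If $a,b\in G(g)$, then $a+b\in G(2g)\cup\{0\}$. If $0$ is a nonempty sum of at most $2^r$ elements of $G(g)$, then $2^rg=0$.*

*Proof.* If $a+b\ne0$, then
$$2g=\langle a,b\rangle g=\langle a+b\rangle\langle1,ab\rangle g=\langle a+b\rangle\,2g.$$
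For the second assertion, note that $r\ge1$ and group the terms in pairs, with possibly one left over. If some pair has sum zero, then $-1\in G(g)$, so $2g=0$. Otherwise $0$ is a nonempty sum of at most $2^{r-1}$ elements of $G(2g)$, and induction applies. ∎

The second lemma is Scharlau's norm principle.

**Lemma 2.2.** *Let $E$ be an étale $K$-algebra. If $g$ vanishes in $W(A\otimes_KE,\sigma\otimes1)$, then $N_{E/K}(E^\times)\subseteq G(g)$.*

*Proof.* We may assume that $E$ is a field. For a Scharlau transfer $t_*$ from $E$ to $K$ and $\psi\in W(E)$, Frobenius reciprocity gives $t_*(\psi)g=t_*(\psi g_E)=0$.

Let $b\in E^\times$. If $[E:K(b)]$ is even, then $N_{E/K}(b)$ is a square. If it is odd, then the transfer $W(E)\to W(K(b))$ is surjective. Moreover, a suitable transfer $W(K(b))\to W(K)$ sends $\langle1,-b\rangle$ to $\langle1,-N_{K(b)/K}(b)\rangle$. For both facts see [Lam, Ch. VII, §2]. Hence $\langle1,-N_{E/K}(b)\rangle g=0$. ∎

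## 3. The space of real places

In §§3–5 the field $K$ is real. Its *real holomorphy ring* is
$$H=\{x\in K:\ N\pm x\text{ are totally positive for some }N\in\mathbb N\}.$$
We recall some standard facts; see [Be] for background.

The ring $H$ contains $\mathbb Q$. If $\sum x_i^2\in H$, then every $x_i\in H$. For $(a,b)\ne(0,0)$ in $K^2$, the quotients of $a^2$, $ab$, $b^2$ by $a^2+b^2$ lie in $H$. Hence $(aH+bH)^2=(a^2+b^2)H$, and $H$ is a Prüfer domain with fraction field $K$. In particular, $H$ is integrally closed. If $K$ is pythagorean, then $aH+bH=\sqrt{a^2+b^2}\,H$, so $H$ is a Bézout domain.

Finitely generated torsion-free modules are projective over a Prüfer domain, and free over a Bézout domain. The integral closure of a Prüfer domain in an algebraic extension of its fraction field is again Prüfer.

Let $M$ be the set of ring homomorphisms $H\to\mathbb R$, with the topology of pointwise convergence. This is the space of real places of $K$. It is compact Hausdorff, being closed in a product of compact intervals. For $x\in H$ put $\hat x(\lambda)=\lambda(x)$. We use two properties.

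**(H1)** Every continuous real function on a closed subset of $M$ is a uniform limit of functions $\hat x$ with $x\in H$. This follows from the theorems of Tietze and Stone–Weierstrass.

**(H2)** If $\hat x<0$ on $M$, then $-x$ is a nonzero sum of squares. Indeed, every ordering of $K$ defines a point of $M$ by taking standard parts, so $-x$ is totally positive.

We write $\dim$ for covering dimension. For certain rational function fields, $\dim M$ was studied in [BKKMP].

**Proposition 3.1.** $\dim M\le p(K)$.

*Proof.* Let $p=p(K)<\infty$. By Alexandroff's characterization of dimension [En, §3.2], it suffices to extend every continuous map $\phi:C\to S^p$, with $C\subseteq M$ closed and nonempty, to all of $M$.

By (H1), choose $v\in H^{p+1}$ with $|\hat v-\phi|<\frac12$ on $C$. The nonzero element $v\cdot v$ is a sum of $p$ squares. So $v\cdot v=v'\cdot v'$ for some $v'\in K^p\times\{0\}$. By Witt's theorem, some $T\in O_{p+1}(K)$ maps $v'$ to $v$.

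Put $e=T(0,\dots,0,1)$. Then $e\cdot e=1$ and $e\cdot v=0$. Hence $e\in H^{p+1}$, and $\hat e:M\to S^p$ is continuous with $|\hat e\cdot\phi|<\frac12$ on $C$. The maps $\phi$ and $\hat e|_C$ are nowhere antipodal, so they are homotopic. By Borsuk's homotopy extension theorem, $\phi$ extends to $M$. ∎

**Corollary 3.2.** *Let $p=p(K)<\infty$. For every open cover of $M$ there is a finite partition of unity $(\phi_a)$ such that:*

- *each support lies in a member of the cover;*
- *the indices can be coloured $0,\dots,p$ so that distinct indices of the same colour have disjoint supports.*

*Proof.* Choose a finite open refinement whose nerve has dimension at most $p$, and map $M$ to the nerve by a subordinate partition of unity. In the barycentric subdivision, give colour $j$ to the open stars of the barycentres of the $j$-simplices. Stars of the same colour are disjoint. The preimages of these stars refine the given cover. Take a partition of unity with supports in these preimages. ∎

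For pythagorean fields we also need an elementary variant of Michael's selection theorem.

**Lemma 3.3.** *Suppose $\dim M\le1$. Let $\Omega\subseteq M\times\mathbb R^d$ be open, with every fibre $\Omega_\lambda$ nonempty and path connected. Then Ω contains the graph of a continuous map $M\to\mathbb R^d$.*

*Proof.* Choose finitely many closed sets $C_i$ whose interiors cover $M$, and vectors $v_i$ with $C_i\times\{v_i\}\subseteq\Omega$. For each $\lambda$ and all $i,j$ with $\lambda\in C_i\cap C_j$, choose a path $\gamma^\lambda_{ij}$ from $v_i$ to $v_j$ in $\Omega_\lambda$. Choose an open neighbourhood $U_\lambda$ of $\lambda$ such that:

- $U_\lambda$ lies in some $C_i$;
- $U_\lambda$ misses every $C_i$ that does not contain $\lambda$;
- all the paths $\gamma^\lambda_{ij}$ lie in $\Omega_\mu$ for every $\mu\in U_\lambda$.

Take a star refinement of $(U_\lambda)$ and refine it using $\dim M\le1$. We get a finite cover by nonempty open sets $V_a$ whose nerve is a graph, and such that $V_a\cup V_b$ lies in some $U_\lambda$ whenever $V_a\cap V_b\neq\emptyset$.

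Choose $i(a)$ with $V_a\subseteq C_{i(a)}$, and send the vertex $a$ to $v_{i(a)}$. For each edge $ab$, choose $U_\lambda\supseteq V_a\cup V_b$. Then $\lambda\in C_{i(a)}\cap C_{i(b)}$, and we map the edge along $\gamma^\lambda_{i(a)i(b)}$. This defines a map from the nerve to $\mathbb R^d$. Compose it with the map from $M$ to the nerve given by a subordinate partition of unity. The composite has its graph in Ω. ∎

## 4. Integral models

By an *$H$-order* we mean a nonzero $H$-algebra Λ that is finitely generated and projective as an $H$-module. For $\lambda\in M$, its *fibre* is the finite-dimensional real algebra $\Lambda_\lambda=\Lambda\otimes_{H,\lambda}\mathbb R$. We write $x_\lambda$ for the image of $x\in\Lambda$. The image of Λ is dense in $\Lambda_\lambda$, because it is a $\mathbb Q$-subspace that spans $\Lambda_\lambda$.

In this section, $A$ is a finite-dimensional simple $K$-algebra with arbitrary centre, and σ is a $K$-linear involution on $A$. Put $\bar A=A\otimes_K\bar K$ and $\Gamma=\operatorname{Gal}(\bar K/K)$. The algebra $\bar A$ is a product of matrix algebras. The next lemma is an instance of reduction to a finite structure group (compare [CGR]), and we prove it directly.

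**Lemma 4.1.** *The algebra $\bar A$ has a basis of matrix units $(e_{ij})$ that is permuted by Γ and by σ, up to multiplication by roots of unity.*

*Proof.* Choose $x\in A$ with separable reduced characteristic polynomial, taking $x$ skew if σ is symplectic and symmetric otherwise. Such an $x$ exists, because the condition is Zariski open and is met over $\bar K$ by suitable diagonal matrices.

The element $x$ and the centre of $A$ generate a σ-stable maximal étale subalgebra $T$. The group $\Gamma\times\langle\sigma\rangle$ permutes the primitive idempotents $e_i$ of $T\otimes\bar K$. Write $i\sim j$ if $e_i\bar Ae_j\ne0$. In that case this space is a line.

Let $\mathcal E$ be the set of families $(e_{ij})_{i\sim j}$ with
$$e_{ij}\in e_i\bar Ae_j,\qquad e_{ii}=e_i,\qquad e_{ij}e_{jk}=e_{ik}.$$
It is a principal homogeneous space under the group $Z$ of families $(z_{ij})_{i\sim j}$ in $\bar K^\times$ with $z_{ij}z_{jk}=z_{ik}$. The group $\Gamma\times\langle\sigma\rangle$ acts compatibly on $\mathcal E$ and $Z$, with finite orbits. Here σ reverses the order of the two indices.

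The group $Z$ is isomorphic to a power of $\bar K^\times$, so it is divisible. Therefore $\mathcal E/Z_{\rm tors}$ is an affine space over $\mathbb Q$, and the action on it is affine. The barycentre of an orbit is a fixed point. Any representative of this point is the required basis. ∎

**Proposition 4.2.** *If $r\times(A,\sigma)$ is hyperbolic, then there is a σ-stable $H$-order $\Lambda\subseteq A$ such that $r\times(\Lambda,\sigma)$ is hyperbolic.*

*Proof.* Let $S$ be the integral closure of $H$ in $\bar K$. It is a Prüfer domain containing all roots of unity. With $(e_{ij})$ as in Lemma 4.1, put
$$R=M_r\Bigl(\bigoplus Se_{ij}\Bigr)\subseteq\bar R=M_r(\bar A).$$
Then $R$ is a product of matrix rings over $S$, and it is stable under Γ and $*$.

Let $e_0\in M_r(A)$ be an idempotent with $e_0^*=1-e_0$, and put $\mathfrak a=e_0\bar R$. This right ideal is Γ-stable. Its left annihilator is $\bar R(1-e_0)=\mathfrak a^*$.

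The module $R/(\mathfrak a\cap R)$ is finitely generated and torsion-free over $S$. It is therefore projective over $S$, and hence over $R$ by Morita theory. So $\mathfrak a\cap R=fR$ for an idempotent $f\in R$.

Since $\mathfrak a=f\bar R$, the element $1-f$ lies in the left annihilator $\mathfrak a^*$. Hence $e_1=\frac12(f+1-f^*)$ lies in $\mathfrak a\cap R$ and satisfies $e_1+e_1^*=1$. Let $e$ be the average of the finite Γ-orbit of $e_1$. Then
$$e\in\mathfrak a\cap R\cap M_r(A),\qquad e+e^*=1.$$
As $e^*e\in\mathfrak a^*\mathfrak a=0$, we get $e=(e+e^*)e=e^2$.

Choose a finite Galois extension $K'/K$ with all $e_{ij}\in A\otimes K'$. Consider the coordinates of the entries of $e$ in the basis $(e_{ij})$, and the finitely many roots of unity occurring in Lemma 4.1. These elements lie in $S\cap K'$. Together with their conjugates, they generate an $H$-algebra $S_0$ that is finitely generated as an $H$-module.

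The ring $\bigoplus S_0e_{ij}$ is stable under σ and $\operatorname{Gal}(K'/K)$. Let $\Lambda\subseteq A$ be its ring of Galois invariants. It is the image of the $H$-linear averaging operator, so it is a finitely generated $H$-module. It is torsion-free, hence projective. Finally, Λ is σ-stable and $e\in M_r(\Lambda)$. ∎

**Lemma 4.3.** *For Λ as in Proposition 4.2 and every $\lambda\in M$, there is $x\in\Lambda_\lambda$ with $\sigma(x)x=-1$.*

*Proof.* Let $B$ be the quotient of $\Lambda_\lambda$ by its radical. Then $r\langle1\rangle=0$ in $W(B,\sigma)$. By Morita theory and the classification of hermitian and skew-hermitian forms over $\mathbb R$, $\mathbb C$ and $\mathbb H$, the group $W(B,\sigma)$ is a direct sum of copies of $\mathbb Z$ and $\mathbb Z/2$. Thus $2\langle1\rangle=0$, and so $\langle1\rangle\cong\langle-1\rangle$ over $B$.

Lifting an isometry gives $y\in\Lambda_\lambda$ with $\sigma(y)y=-(1+\nu)$, where $\nu$ is symmetric and nilpotent. Take $x=y(1+\nu)^{-1/2}$, defined by the finite binomial series. ∎

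## 5. From approximate to exact identities

Call an element of a finite-dimensional real algebra *admissible* if left multiplication by it has no eigenvalue in $(-\infty,0]$.

Let Λ be any $H$-order and let $u\in\Lambda$. Left multiplication by $u$ has a characteristic polynomial $\chi_u\in H[X]$, and $\lambda(\chi_u)$ is the characteristic polynomial of $u_\lambda$. By continuity of roots, the set
$$U(u)=\{\lambda\in M:u_\lambda\text{ is admissible}\}$$
is open. Let $K[u]$ denote the subalgebra of $\Lambda\otimes_HK$ generated by $u$.

**Lemma 5.1.** *Suppose $U(u)\ne\emptyset$. There is an étale $K$-algebra $E$ with the following properties.*

(a) *The element $u$ is the square of a unit of $K[u]\otimes_KE$.*

(b) *Let $C,C'\subseteq M$ be disjoint closed sets with $\emptyset\ne C\subseteq U(u)$. Then some $c\in H\cap N_{E/K}(E^\times)$ satisfies $\hat c<0$ on $C$ and $\hat c>0$ on $C'$.*

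*Proof.* Let $u_1,\dots,u_d\in\bar K$ be the distinct roots of $\chi_u$. They are nonzero because $U(u)\neq\emptyset$, so $u$ is a unit of $K[u]$. The polynomial $g=\prod(X-u_j)$ lies in $H[X]$, since $H$ is integrally closed. It divides $\chi_u$ in $H[X]$, and $g(u)$ is nilpotent.

Let Σ be the set of the $2^d$ maps $\rho:\{u_1,\dots,u_d\}\to\bar K$ with $\rho(u_j)^2=u_j$. The group $\Gamma=\operatorname{Gal}(\bar K/K)$ acts on Σ by $\rho\mapsto\gamma\rho\gamma^{-1}$. Let $E$ be the étale algebra of Γ-equivariant maps $\Sigma\to\bar K$.

(a) Let $P_\rho$ be the polynomial of degree less than $d$ with $P_\rho(u_j)=\rho(u_j)$ for all $j$. The family $(P_\rho)$ is equivariant, so it defines $P\in E[X]$ with $P^2\equiv X\pmod g$. Thus $P(u)^2=u(1+\nu)$ with $\nu$ nilpotent. Since $1+\nu$ is the square of a unit, so is $u$.

(b) Define $\theta\in E$ by $\theta(\rho)=\sum_j\rho(u_j)$. Its characteristic polynomial is
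$$f(X)=\prod_{\varepsilon\in\{\pm1\}^d}\Bigl(X-\sum_j\varepsilon_j\sqrt{u_j}\Bigr).$$
The coefficients of $f$ are universal integer polynomials in the coefficients of $g$. Hence $f\in H[X]$. Moreover, $\lambda(f)$ is given by the same formula, with the $u_j$ replaced by the complex roots $z_1,\dots,z_d$ of $\lambda(g)$, counted with multiplicity.

Let $\lambda\in U(u)$. No $z_j$ lies in $(-\infty,0]$, so we may choose each $\sqrt{z_j}$ with positive real part. Put
$$\alpha=\sum_j\sqrt{z_j},\qquad\delta=\min_j\operatorname{Re}\sqrt{z_j}>0.$$
The number $\alpha$ is real, because the multiset of the $z_j$ is stable under conjugation. It is a root of $\lambda(f)$, and every other choice of signs gives a root with real part at most $\alpha-2\delta$. So the monic real polynomial $\lambda(f)$ is negative at $\xi(\lambda)=\alpha-\delta$. By continuity of roots, $\xi$ is continuous on $U(u)$.

The coefficients of $f$ are bounded on $M$. So there is a constant $\beta$ with $\lambda(f)(\beta)>0$ for all $\lambda\in M$. By (H1), choose $t\in H$ with $\hat t$ close to $\xi$ on $C$ and close to $\beta$ on $C'$. By compactness, if the approximation is close enough, then
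$$c=f(t)=N_{E/K}(t-\theta)$$
has the required signs. In particular $c\ne0$, so $t-\theta\in E^\times$. ∎

**Corollary 5.2.** *If $U(u)=M$, then $u=y^2+wz^2$, where $y,z\in K[u]$ and $w$ is a sum of squares in $K$.*

*Proof.* Apply Lemma 5.1 with $C=M$ and $C'=\emptyset$. By (H2), the resulting norm is $-w$ for a nonzero sum of squares $w$.

Let $F$ be a residue field of $K[u]$. The form $\langle1,-u\rangle$ over $F$ becomes hyperbolic over $F\otimes_KE$. Lemma 2.2, applied to $(F,\mathrm{id})$, gives $\langle1,w\rangle\langle1,-u\rangle=0$ in $W(F)$. Hence $\langle1,w\rangle$ represents $u$ over $F$.

By the Chinese remainder theorem, there are $y,z\in K[u]$ with $y^2+wz^2=u(1+\nu)$ and $\nu$ nilpotent. Divide $y$ and $z$ by $(1+\nu)^{1/2}$. ∎

## 6. Proofs of Theorems A and B

### Reductions for Theorem A

The second assertion follows from the first and the Lewis–Unger theorem, since $3\cdot2^k+2\le2^{k+2}$ for $k\ge1$.

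If $K$ is nonreal, then $W(K)$ is annihilated by $2s(K)$. This is a power of 2 that is at most $2p$, so the first assertion holds.

Assume now that $K$ is real. Given a torsion form, pass to its adjoint algebra with involution and treat the σ-stable factors separately. A pair of factors exchanged by the involution is hyperbolic. So we may assume that $A$ is simple and that the torsion class is $h=\langle1\rangle\in W(A,\sigma)$. Fix $\Lambda\subseteq A$ as in Proposition 4.2.

### The general bound

Let $\lambda\in M$. By Lemma 4.3 and density, there is $x\in\Lambda$ such that $u=-\sigma(x)x$ satisfies $\lambda\in U(u)$. Let $E$ be given by Lemma 5.1, and write $u=v^2$ with $v$ a unit of $K[u]\otimes E$. Then $v$ is symmetric and
$$\sigma(xv^{-1})\,xv^{-1}=-1.$$
So $2h$ vanishes over $E$. By Lemma 2.2, the elements $c$ of Lemma 5.1(b) lie in $G(2h)$.

The sets $U(u)$ obtained in this way cover $M$. Apply Corollary 3.2 to this cover, and let $C_a$ be the nonempty supports. For each $a$, Lemma 5.1(b) gives an element of $H\cap G(2h)$ that is negative on $C_a$ and positive on the other supports of the same colour.

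Let $c_j\in H\cap G(2h)$ be the product of these elements over all $a$ of colour $j$. Then $\hat c_j$ is negative on every support of colour $j$. Since the supports cover $M$,
$$\sum_{j=0}^p\hat c_j\cdot\max(0,-\hat c_j)^2<0\quad\text{on }M.$$
By (H1), there are $t_j\in H$ such that $\sum c_jt_j^2$ is negative on $M$. By (H2), there are $y_1,\dots,y_p\in K$ with
$$c_0t_0^2+\dots+c_pt_p^2+y_1^2+\dots+y_p^2=0.$$

Each nonzero term $c_jt_j^2$ lies in $G(2h)$, and there is at least one such term. By Lemma 2.1, each nonzero sum of two squares also lies in $G(2h)$. Thus $0$ is a nonempty sum of at most $p+1+\lceil p/2\rceil$ elements of $G(2h)$. If $2^m\ge3p+2$, this number is at most $2^{m-1}$. Lemma 2.1 now gives $2^mh=0$.

### The pythagorean case

Suppose $p=1$. Then Λ is a free $H$-module and $\dim M\le1$.

Put $\Lambda'=\Lambda\oplus\Lambda i$, where $i$ is central and $i^2=-1$. Give it the involution $(a+bi)^*=\sigma(a)-\sigma(b)i$. An $H$-basis of $\Lambda'$ identifies every fibre $\Lambda'_\lambda$ with $\mathbb R^d$. The multiplication and involution then depend continuously on $\lambda$. Therefore
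$$\Omega=\{(\lambda,x):\ x\in\Lambda'_\lambda,\ -x^*x\text{ is admissible}\}$$
is open in $M\times\mathbb R^d$. Its fibres are nonempty by Lemma 4.3.

We claim that they are path connected. An admissible element $v$ has a principal logarithm $\log v\in\mathbb R[v]$. It satisfies $(\log v)^*=\log(v^*)$ and $\log(v^{-1})=-\log v$. Put $v^t=\exp(t\log v)$; this element is admissible for $0\le t\le1$.

Let $x\in\Omega_\lambda$ and $u=-x^*x$. The path $x_t=xu^{-t/2}$, for $0\le t\le1$, satisfies $-x_t^*x_t=u^{1-t}$. So it joins $x$ within $\Omega_\lambda$ to a solution of $x^*x=-1$.

These solutions form a coset of the group $\mathcal U=\{g\in\Lambda'_\lambda:g^*g=1\}$. It remains to show that $\mathcal U$ is path connected. The group $\mathcal U$ contains the unit circle of $\mathbb C=\mathbb R[i]$. Given $g\in\mathcal U$, choose $\zeta$ on this circle so that $\zeta g$ is admissible. This is possible because $g$ is invertible and has finite spectrum. Then $\log(\zeta g)$ is skew, so $(\zeta g)^t$ joins $1$ to $\zeta g$ within $\mathcal U$. Moving $\zeta$ to 1 joins $\zeta g$ to $g$. This proves the claim.

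By Lemma 3.3, Ω contains the graph of a continuous map. Approximating its coordinates by (H1), we obtain $x\in\Lambda'$ such that $u=-x^*x$ satisfies $U(u)=M$.

Since $K$ is pythagorean, Corollary 5.2 gives $u=y^2+z^2$ with $y,z\in K[u]$. The elements $y$ and $z$ are symmetric and commute. So $v=y+iz$ satisfies $v^*v=u$. Hence $v$ is invertible, and $x'=xv^{-1}$ satisfies $x'^*x'=-1$.

Write $x'=a+bi$ with $a,b\in A$. The matrix
$$T=\begin{pmatrix}a&-b\\ b&a\end{pmatrix}\in M_2(A)$$
satisfies $T^*T=-1$. Thus $\langle1,1\rangle\cong\langle-1,-1\rangle$ over $(A,\sigma)$, and $4h=0$. This completes the proof of Theorem A. ∎

### Proof of Theorem B

Put $p=p(K)$. As $L$ is nonreal, some multiple of $(L,\mathrm{id})$ is hyperbolic. Let $\Lambda\subseteq L$ be given by Proposition 4.2.

By Lemma 4.3, density and continuity, each point of $M$ has an open neighbourhood $U$ and an element $x\in\Lambda$ with the following property: for every $\mu\in U$, all eigenvalues of $x_\mu^2$ have negative real part. Apply Corollary 3.2 to this cover. We get a coloured partition of unity $(\phi_a)$ and elements $x_a\in\Lambda$ that have this property on the support of $\phi_a$.

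For scalars $t=(t_a)$, put
$$u(t)=-\sum_{j=0}^p\Bigl(\sum_{a\text{ of colour }j}t_ax_a\Bigr)^2.$$
In $\Lambda_\mu$, the choice $t_a=\sqrt{\phi_a(\mu)}$ gives
$$u(t)=-\sum_a\phi_a(\mu)(x_a)_\mu^2,$$
because supports of the same colour are disjoint. As $\Lambda_\mu$ is commutative, the eigenvalues of an element are its images under the $\mathbb R$-algebra homomorphisms $\Lambda_\mu\to\mathbb C$. So all eigenvalues of this element have positive real part.

The coefficients of the characteristic polynomial of $u(t)$ are polynomials in $t$ over $H$. By (H1) and compactness, we can therefore choose $t_a\in H$ such that $u=u(t)\in\Lambda$ satisfies $U(u)=M$.

By construction, $-u$ is a sum of $p+1$ squares in $L$. By Corollary 5.2, so is $u$. We have $u\ne0$ and $p+1\le2^n$. The nonzero sums of $2^n$ squares form a group, by Pfister's theorem. Hence $-1$ is a sum of $2^n$ squares in $L$.

Finally, Pfister proved that $p(K(X))\le2^{n+1}$ if and only if $s(L)\le2^n$ for all finite nonreal extensions $L/K$; see [Lam, Ch. XI, §5] or [BZ, §1]. ∎

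## 7. Proof of Theorem C

We first construct a real field $F$ with $p(F)<2^n$ and a biquadratic extension $L=F(\sqrt a,\sqrt b)$ of level $2^n$.

Consider the following condition on $F$ and $a,b\in F^\times$.

**(S)** Each of the sign patterns $(+,-)$, $(-,+)$, $(-,-)$ of $(a,b)$ occurs at some ordering of $F$.

Under (S), none of $a$, $b$, $ab$ is a square, so $[L:F]=4$. Moreover,
$$-w\notin L^{\times2}\quad\text{for every totally positive }w\in F.\tag{1}$$
Indeed, otherwise one of $-w$, $-wa$, $-wb$, $-wab$ would be a square in $F$. But each of these is negative at one of the three orderings.

**The case $n=1$.** Let $F$ be the field of all totally real algebraic numbers, which is pythagorean. Put $a=2\cos(2\pi/7)$ and $b=-1-a$. The three conjugates of $a$ lie in $(0,\infty)$, $(-\infty,-1)$ and $(-1,0)$, so (S) holds. The element $-1=a+b$ is a sum of two squares in $L$. By (1) it is not a square, so $s(L)=2$.

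**The case $n\ge2$.** We use Merkurjev's method of iterated function fields, as in [Ho]. Start with the rational function field
$$F_0=\mathbb R(a,t_1,\dots,t_{2^n-2}),\qquad b=-\Bigl(1+a+\sum t_i^2\Bigr).$$
Call an extension $F/F_0$ *good* if it satisfies (S) and $F(\sqrt a,\sqrt b)$ has level $2^n$.

The field $F_0$ satisfies (S). Also $F_0(\sqrt a,\sqrt b)$ is the function field of $(2^n+1)\times\langle1\rangle$ over $\mathbb R$, which has level $2^n$ by Pfister's theorem [Lam, Ch. XI, §2]. So $F_0$ is good. A union of a chain of good fields is good.

Let $F$ be good and let $w\in F$ be a nonzero sum of squares. Put
$$q=(2^n-1)\times\langle1\rangle\perp\langle-w\rangle.$$
We claim that $F(q)$ is good. The form $q$ is indefinite at every ordering. So every ordering of $F$ extends to $F(q)$, and (S) persists.

Suppose $s(L(q))<2^n$. Then the anisotropic Pfister form $2^n\times\langle1\rangle$ over $L$ becomes hyperbolic over $L(q)$. By the Cassels–Pfister subform theorem [Lam, Ch. X, §4], $q_L$ is similar to a subform of it. The dimensions agree, so comparing determinants gives $-w\in L^{\times2}$. This contradicts (1), and the claim follows.

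In $F(q)$, the element $w$ is a sum of $2^n-1$ squares. Perform this extension successively for all nonzero sums of squares of $F$, taking unions at limit stages. Repeat the whole process countably many times. The union is a good field with Pythagoras number less than $2^n$.

**The algebra with involution.** For either case, put $K=F((x))((y))$. Since $F$ is real, $K$ is real and $p(K)=p(F)<2^n$. Its biquadratic extension $L((x))((y))$ has level $2^n$. This proves the first assertion.

Let $D=(a,x)_K\otimes_K(b,y)_K$, with standard generators $\alpha,X,\beta,Y$ whose squares are $a,x,b,y$. Let σ be the involution fixing all four generators. It is a tensor product of two orthogonal involutions, so $\Psi=(D,\sigma)$ is orthogonal of degree 4.

The involution σ is the identity on $L=F(\alpha,\beta)$. Since $2^{n+1}\times(L,\mathrm{id})$ is hyperbolic, so is $2^{n+1}\times\Psi$. Hence $\operatorname{sign}\Psi=0$.

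Elements of $D$ are iterated Laurent series $\sum c_{\mu\nu}X^\mu Y^\nu$ with $c_{\mu\nu}\in L$. Here $X$ and $Y$ commute with each other and normalize $L$. Order the monomials lexicographically, comparing $\nu$ first.

Let $z_1,\dots,z_{2^n}\in D$ be not all zero. Let $Z$ be the least monomial occurring in any of them, and let $c_j\in L$ be its coefficient in $z_j$. The term of $\sum_j\sigma(z_j)z_j$ belonging to the monomial $Z^2$ is
$$Z\Bigl(\sum_jc_j^2\Bigr)Z.$$
It is nonzero because $s(L)=2^n$. Thus the hermitian form $2^n\times\langle1\rangle$ over $(D,\sigma)$ is anisotropic, and $2^n\times\Psi$ is not hyperbolic. ∎

## 8. Proof of Theorem D

Now $K$ is arbitrary, and $I\subseteq W(K)$ is the fundamental ideal. The Arason–Pfister Hauptsatz says that a form in $I^d$ of dimension less than $2^d$ is hyperbolic.

For a Pfister form π, let $J(\pi)$ be the ideal generated by those forms $\langle1,-b\rangle$ that annihilate π. Then $\pi J(\pi)=0$. Since $\langle1,-b\rangle^2=2\langle1,-b\rangle$, expanding a square shows that
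$$z^2\in2J(\pi)\quad\text{for all }z\in J(\pi).\tag{2}$$

Every $x\in I^d$ is a signed sum of $d$-fold Pfister forms τ, and these satisfy $\tau^2=2^d\tau$. Hence $x^2\equiv2^dx \pmod{I^{2d+1}}$. By induction on $r$,
$$x^r\equiv2^{(r-1)d}x\pmod{I^{rd+1}}.\tag{3}$$

**Lemma 8.1.** *Let π be an $e$-fold Pfister form and let $d\ge1$. Assume that $\operatorname{char}K=0$ or $d=1$. If $x\in I^d$ and $\pi x\in I^{e+d+1}$, then $x\in I^{d+1}+J(\pi)$.*

*Proof.* This is clear if $e=0$ or π is hyperbolic. By the Hauptsatz, $\pi\langle1,-b\rangle\in I^{e+2}$ implies $\pi\langle1,-b\rangle=0$. This settles the case $d=1$, because every class in $I/I^2$ is represented by some $\langle1,-b\rangle$.

In characteristic zero we use two theorems of Orlov, Vishik and Voevodsky [OVV, Theorems 3.3 and 4.1]. The graded ring $\bigoplus I^j/I^{j+1}$ is Milnor K-theory modulo 2. In this ring, the annihilator of a nonzero symbol is generated as an ideal by its elements of degree 1. The general case therefore follows from the case $d=1$. ∎

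**Proposition 8.2.** *Let π be a Pfister form, let $\dim\varphi<2^{\ell+1}$, and let $r\ge2$. If $\pi\varphi^r=0$ in $W(K)$, then $2^m\pi\varphi=0$ for $m=(r-1)\binom{\ell+1}2$. If $r=2$, this also holds for $m=1+\binom\ell2$.*

*Proof.* Odd-dimensional forms are not zero divisors in $W(K)$ [BU, Corollary 2.5]. So we may assume that $\varphi\in I$ and $\ell\ge1$. In positive characteristic we have $4=0$ in $W(K)$. There only the case $\ell=1$, $r=2$ needs proof, and in that case the argument below uses Lemma 8.1 only for $d=1$.

Let π be $e$-fold. For $1\le d\le\ell+1$, we construct a nondecreasing sequence of integers $a_d$ and decompositions
$$\varphi=x_d+z_d,\qquad x_d\in I^d,\qquad z_d\in J(2^{a_d}\pi).$$
Start with $a_1=0$, $x_1=\varphi$ and $z_1=0$.

Given the decomposition for $d$, we have
$$2^b\pi x_d^r=0\tag{4}$$
with $b=a_d$, because $2^{a_d}\pi$ annihilates both $z_d$ and $\varphi^r$. By (3) and (4),
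$$2^{b+(r-1)d}\pi x_d\in I^{b+e+rd+1}.$$
Apply Lemma 8.1 to the Pfister form $2^{b+(r-1)d}\pi$. It gives the next decomposition, with
$$a_{d+1}=b+(r-1)d.$$
Hence $a_{\ell+1}=(r-1)\binom{\ell+1}{2}$.

If $r=2$, each step with $d\ge2$ can be improved. We then have $a_d\ge a_2=1$, and (2) gives
$$x_d^2=\varphi^2-2\varphi z_d+z_d^2\in\varphi^2+2J(2^{a_d}\pi).$$
So (4) holds with $b=a_d-1$, and we may take $a_{d+1}=a_d+d-1$. This gives $a_{\ell+1}=1+\binom\ell2$.

In either case put $m=a_{\ell+1}$. Then $2^m\pi\varphi=2^m\pi x_{\ell+1}$ lies in $I^{m+e+\ell+1}$. It is represented by a form of dimension less than $2^{m+e+\ell+1}$, so it is zero by the Hauptsatz. ∎

*Proof of Theorem D.* Suppose that $2^m\times\Psi$ is not hyperbolic. We use the theorems of Karpenko and Tignol [K1, K2]. A non-hyperbolic orthogonal or unitary involution remains non-hyperbolic over some extension of the base field that splits the algebra. A non-hyperbolic symplectic involution remains non-hyperbolic over some extension over which the algebra has index 2.

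After such an extension, $\Psi\simeq\operatorname{Ad}(\varphi)\otimes\Phi$ with $\dim\varphi=n$ [BU, Proposition 3.4]. Here Φ is the base field, a quadratic extension or a quaternion algebra, with its canonical involution. Let π be the norm form of Φ, a Pfister form. By Jacobson's theorem, $\operatorname{Ad}(\psi)\otimes\Phi$ is hyperbolic if and only if $\pi\psi=0$ [BU, Theorem 4.6].

In the orthogonal and unitary cases, $\Phi^{\otimes r}\simeq\Phi$, so the hypothesis gives $\pi\varphi^r=0$. In the symplectic case, $\Phi^{\otimes2}\simeq\operatorname{Ad}(\pi)$ by [BU, Proposition 3.15], and $\pi^2=4\pi$. So the hypothesis gives
$$0=\pi^{\lceil r/2\rceil}\varphi^r=4^{\lceil r/2\rceil-1}\pi\varphi^r.$$

Thus in every case $2^j\pi\varphi^r=0$ for some $j\le r-1$, with $j=0$ if $r=2$. Proposition 8.2, applied to the Pfister form $2^j\pi$, gives $2^m\pi\varphi=0$ for the value of $m$ in Theorem D. Hence $2^m\times\Psi$ is hyperbolic over the extension, a contradiction. ∎
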